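\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propos}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\partial}
\numberwithin{equation}{section}

\title[Formally Equivalent Real-Algebraic CR-Manifolds]{Linear Differential Equations and Formally Equivalent Real-Algebraic CR-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that formally equivalent germs of real-algebraic CR-manifolds need not be holomorphically equivalent. In fact, $\C^{15}$ contains a one-parameter family of Levi nondegenerate real-algebraic CR-manifolds that are all formally, and even smoothly, equivalent at the origin, while no two of them are holomorphically equivalent there. This follows from a general correspondence. To a linear differential operator $\LL$ with polynomial coefficients we attach real-algebraic CR-manifolds $M_g$, indexed by polynomial right-hand sides $g$. The germs of $M_g$ and $M_{g'}$ are formally, smoothly or holomorphically equivalent exactly when $\LL\varphi=g'-g$ has a formal, smooth or convergent solution. As further applications, real-algebraic CR-manifolds can have infinitely many holomorphic moduli within one formal class, and their formal equivalences can diverge arbitrarily fast.
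\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper answers, in the negative, the question whether the formal and the holomorphic classifications of real-algebraic CR-manifolds agree. The approach comes from the work of I.~Kossovskiy and R.~Shafikov \cite{KS1}, who replaced a nonminimal real hypersurface by a singular differential equation and read its CR-geometry from the solutions. We go in the opposite direction, and build an arbitrary linear differential equation with polynomial coefficients into a nonminimal real-algebraic CR-manifold. The resulting dictionary is tabulated below.

Two germs of real-analytic generic submanifolds of $\C^N$ may be compared by means of local biholomorphisms, of $C^\infty$ CR-diffeomorphisms, or of invertible formal power series maps. We call the germs \emph{holomorphically}, \emph{smoothly} or \emph{formally equivalent}, respectively. Each relation implies the next one. Invariants computed from Taylor coefficients, as in the method of normal forms, see only the last relation, so it is important to know when the three coincide.

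They coincide for Levi nondegenerate hypersurfaces, by the work of S.~Chern and J.~Moser \cite{CM}, and for all minimal generic submanifolds, by a theorem of M.\,S.~Baouendi, N.~Mir and L.~Rothschild \cite{BMR}. Baouendi, Rothschild and D.~Zaitsev \cite{BRZ} proved the same for an arbitrary connected real-analytic submanifold, at all points outside a proper real-analytic subvariety. At complex tangencies of real surfaces the formal and the holomorphic classifications differ, as J.~Moser and S.~Webster \cite{MW} discovered, but such surfaces are not CR-manifolds. The first CR counterexamples were given by Kossovskiy and Shafikov \cite{KS2}, and come from equations with an irregular singularity. Kossovskiy and B.~Lamel \cite{KL} then found hypersurfaces that are smoothly but not holomorphically equivalent.

Real-\emph{algebraic} CR-manifolds are much more rigid. Smooth CR-diffeomorphisms between holomorphically nondegenerate real-algebraic hypersurfaces extend holomorphically (Baouendi, X.~Huang and Rothschild \cite{BHR}). If the CR-orbits have constant dimension, holomorphic maps into real-algebraic sets can be approximated by algebraic ones (Mir \cite{M1}). Closest to our subject, Kossovskiy, Lamel and L.~Stolovitch \cite{KLS} confirmed a conjecture of Mir by proving that all formal equivalences between real-algebraic Levi nonflat hypersurfaces in $\C^2$ converge. Thus the divergence found in \cite{KS2} for hypersurfaces in $\C^2$ is a transcendental effect. This leaves the following problem.

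\smallskip

\emph{Are formally equivalent germs of real-algebraic CR-manifolds holomorphically equivalent? Is this true at least for smoothly equivalent germs?}

\smallskip

We refer to the surveys \cite{M2,LM} for this circle of questions. To our knowledge, neither part of the problem has been answered before. Our first result answers both.

\begin{theo}\label{T1}
There is a family $M_\lambda\subset\C^{15}$, $\lambda\in\R$, of Levi nondegenerate real-algebraic generic submanifolds of CR-dimension one through the origin, whose defining equations are polynomial in $\lambda$, with the following property. For any $\lambda\ne\lambda'$, the germs $(M_\lambda,0)$ and $(M_{\lambda'},0)$ are smoothly, hence formally, equivalent, but they are not holomorphically equivalent.
\end{theo}

F.~Meylan, Mir and Zaitsev \cite{MMZ} proved a CR version of Artin's theorem: a formal map from a minimal real-analytic CR-manifold into a real-algebraic set can be approximated to any order by convergent maps into that set. Algebraicity of the source cannot take the place of minimality here.

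\begin{coro}\label{C1}
There are real-algebraic generic submanifolds $M,M'\subset\C^{15}$ and a formal map $(M,0)\to(M',0)$ whose $1$-jet is not the $1$-jet of any holomorphic map $(M,0)\to(M',0)$.
\end{coro}

In slightly higher dimension the classifications separate further.

\begin{theo}\label{T2}
Each of the following occurs among germs at the origin of Levi nondegenerate real-algebraic generic submanifolds of CR-dimension one in $\C^{18}$.
\begin{enumerate}
\item[(a)] A family of smoothly equivalent germs, parametrized by the infinite-dimensional space of real polynomials in one variable, no two of which are holomorphically equivalent.
\item[(b)] A one-parameter family of formally equivalent germs, no two of which are smoothly equivalent.
\item[(c)] For any given positive sequence $(K_n)$, a formally equivalent pair such that every formal equivalence has, for infinitely many $n$, a Taylor coefficient of order $n$ and modulus greater than $K_n$.
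\end{enumerate}
\end{theo}

Theorems \ref{T1} and \ref{T2} are instances of one general fact.

\begin{theo}\label{T3}
Let $\LL$ be a matrix linear differential operator on $\R^m$ with real polynomial coefficients. There are an integer $N$ and, for each real polynomial right-hand side $g$, a Levi nondegenerate real-algebraic generic submanifold $M_g\subset\C^N$ of CR-dimension one through $0$, with the following property. The germs $(M_g,0)$ and $(M_{g'},0)$ are formally (smoothly, holomorphically) equivalent if and only if the equation
$$\LL\varphi=g'-g$$
has a formal (respectively $C^\infty$, convergent) solution at the origin.
\end{theo}

No assumption is made on the singularities of $\LL$ or on its integrability. In particular, Poincar\'e's linearization problem is contained in the equivalence problem for real-algebraic CR-manifolds.

\begin{coro}\label{C2}
For every real polynomial vector field vanishing at $0$ there are two germs of real-algebraic CR-manifolds that are formally (smoothly, holomorphically) equivalent if and only if the field is formally (respectively smoothly, analytically) linearizable at $0$.
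\end{coro}

Let us explain the method. The solutions of the equation used in \cite{KS1} are the Segre varieties. For a real-algebraic manifold these are algebraic, and so are the CR-orbits \cite{BER1}. There thus seems to be no room for an irregular singularity. Our Segre varieties are governed by a vector field $D$ whose trajectories are polynomial curves, and equivalence reduces to an equation $Dh=\rho$. The operator $\LL$ is placed in a single Taylor coefficient of $D$ along its zero set. The main work is to show that the higher coefficients give no further obstruction, to solvability or to convergence.

For this we construct a sequence of polynomials modelled on the invariants in P.~Roberts' counterexample to Hilbert's fourteenth problem \cite{R} (see \cite{F} for its form in terms of derivations), and prove a factorial estimate for them. The use of an irregular singularity to force divergence is the idea of \cite{KS2}. The comparison of coefficients in Section~4 is in the manner of \cite{CM}.

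\medskip
\begin{center}
\begin{tabular}{|p{5.8cm}|p{5.8cm}|}
\hline
Real-algebraic CR-manifold $M_g$ & Linear system $\LL\varphi=g$\\ \hline
Equivalence $M_0\to M_g$ & Solution of the same regularity\\ \hline
Equivalence class of $M_g$ in the family & Class of $g$ in the cokernel of $\LL$\\ \hline
Moduli within a smooth class & Irregular singularity\\ \hline
Arbitrarily fast divergence & Small divisors\\ \hline
\end{tabular}
\end{center}
\medskip

Section 2 collects background material. Section 3 describes the manifolds and states the intermediate results. The proofs occupy Sections 4--7.

\section{Preliminaries}

\subsection{Segre varieties}
Let $M\subset\C_z\times\C^{N-1}_W$ be a real-analytic generic submanifold of CR-dimension one, with a complex defining equation $W=\Theta(z,\bar z,\bar W)$. Its Segre varieties are the graphs $W=\Theta(z,\chi,\tau)$ with $(\chi,\tau)$ fixed. Together they form the complexification
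$$\mathcal M=\{(z,W,\chi,\tau):\ W=\Theta(z,\chi,\tau)\},$$
on which we use the coordinates $(z,\chi,\tau)$. The fibres of the projections of $\mathcal M$ to $(\chi,\tau)$ and to $(z,W)$ are the integral curves of
\begin{equation}\label{L12}
L_1=\p_z\quad\text{and}\quad L_2=\p_\chi+B\cdot\p_\tau,\qquad B=-\Theta_\tau^{-1}\Theta_\chi .
\end{equation}
We call $M$ \emph{Levi nondegenerate} if its vector-valued Levi form vanishes nowhere.

\subsection{Three classes of equivalences}
A bar over a power series denotes conjugation of its coefficients. A \emph{formal equivalence} $(M,Z_0)\to(M',Z_0')$ is an invertible formal map $H=(F,G)$, centred at $Z_0$ and with $H(Z_0)=Z_0'$, such that
\begin{equation}\label{basic}
G(z,\Theta)=\Theta'\bigl(F(z,\Theta),\bar F(\chi,\tau),\bar G(\chi,\tau)\bigr),\qquad \Theta=\Theta(z,\chi,\tau).
\end{equation}
The pair $(H,\bar H)$ then gives a formal isomorphism $\mathcal M\to\mathcal M'$, which takes $L_1,L_2$ to multiples of $L_1',L_2'$ by units. Holomorphic equivalences are the convergent formal ones.

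A \emph{smooth equivalence} is a germ of a $C^\infty$ diffeomorphism $M\to M'$ whose components are CR-functions. At any point, the Taylor series of a smooth CR-function on a generic submanifold is the restriction of a unique formal holomorphic power series \cite[\S1.7]{BER2}. Hence a smooth equivalence induces a formal equivalence at every point of its domain.

Throughout, $\mathcal C$ is one of three \emph{classes}: formal, smooth, analytic. A function of class $\mathcal C$ is, accordingly, a real formal power series, a real $C^\infty$ germ, or a real convergent power series at $0$. An equivalence of class $\mathcal C$ is a formal, smooth or holomorphic one.

We shall use Borel's theorem with parameters: a formal power series in $x$, whose coefficients are smooth functions of other variables on a fixed open set, is the Taylor expansion along $\{x=0\}$ of a smooth function.

\subsection{Triangular vector fields}
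A real polynomial vector field $D$ on $\R^d$ is \emph{triangular} if the coordinates $w_j$ can be ordered so that each $Dw_j$ depends only on the preceding ones. Successive integration shows that its flow $\gamma_\zeta(w)$ is polynomial in $(\zeta,w)$. It therefore extends to an action of $\C$ on $\C^d$.

For a real polynomial $\rho$ we set
$$J_\rho(\zeta,w)=\int_0^\zeta\rho(\gamma_\kappa(w))\,d\kappa .$$
This is a real polynomial, linear in $\rho$. Since $D(\rho\circ\gamma_\kappa)=\p_\kappa(\rho\circ\gamma_\kappa)$, it satisfies
\begin{equation}\label{J}
(\p_\zeta-D)J_\rho=\rho(w).
\end{equation}

\subsection{Linear systems}
Taking derivatives as new unknowns, and extending the right-hand side by zeros, reduces any linear system to one of first order. This does not affect solvability in any class. We may thus assume that $\LL$ acts on $\varphi=(\varphi_1,\dots,\varphi_\ell)$ by
\begin{equation}\label{op}
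(\LL\varphi)_\mu=\sum_{k=1}^{\ell}\sum_{j=0}^m A_{\mu kj}(t)\,\p_j\varphi_k,\qquad \mu=1,\dots,q.
\end{equation}
Here $t\in\R^m$, the $A_{\mu kj}$ are real polynomials, $\p_j=\p/\p t_j$ for $j\geq1$, and $\p_0$ is the identity.

\section{Formulations of the principal results}

We first attach CR-manifolds to a vector field. Write the coordinates in $\C^{d+3}$ as $(z,W)$, where $W=(u,v,w)\in\C\times\C\times\C^d$. Put $T_k=z^k\bar z^2+z^2\bar z^k$, and
$$T=T_5,\qquad \psi(z,\bar z,w)=z^2\bar z^2+T_3+T_4+\sum_{j=1}^dw_jT_{5+j}.$$

\begin{dfn}
Let $D$ be a triangular vector field on $\R^d$ and $\rho$ a real polynomial. The manifold $M(D,\rho)\subset\C^{d+3}$ consists of the points $(z,u,v,w)$ with
\begin{equation}\label{param}
u=u_0+i\psi(z,\bar z,\omega)+J_\rho(iT,\omega),\qquad v=v_0+i|z|^2,\qquad w=\gamma_{iT}(\omega),
\end{equation}
where $z\in\C$ and $(u_0,v_0,\omega)\in\R\times\R\times\R^d$.
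\end{dfn}

The purpose of $\psi$ is to make the functions $z$ and $w_j$ invariants of the CR-structure.

\begin{thm}\label{CR}
The set $M(D,\rho)$ is a Levi nondegenerate real-algebraic generic submanifold of CR-dimension one through $0$. The germs of $M(D,\rho)$ and $M(D,\rho')$ at $0$ are equivalent in the class $\mathcal C$ if and only if
\begin{equation}\label{coh}
Dh=\rho'-\rho
\end{equation}
has a solution of class $\mathcal C$. The $u$-component of every formal equivalence between them is $u+h(w)$, where $h$ solves \eqref{coh}.
\end{thm}

Next, in the variables $x=(x_1,x_2)$, $y=(y_1,y_2)$ and $s$, let
$$D_0=x_2^8\,\p_{y_1}-x_1^8\,\p_{y_2}-(x_1^8y_1+x_2^8y_2)\,\p_s,\qquad r=x_1^6x_2^7 .$$
The coefficients of $D_0$ lie in the ideal $(x_1^8,x_2^8)$. Hence neither $r$ nor $x_1r$ is in the image of $D_0$. The next multiple $x_1^2r$ is in the image, and the integration can be repeated indefinitely. This is the analytic core of the paper.

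\begin{thm}\label{beta}
There are real polynomials $\beta_n(x,y,s)$, $n\ge0$, such that
$$\beta_0=x_1^2,\qquad D_0\beta_{n+1}=r\beta_n .$$
The polynomial $\beta_n$ is homogeneous of degree $5n+2$ in $x$, and $|\beta_n|\le 49^n/n!$ on the closed unit polydisc of $\C^5$.
\end{thm}

Now let $\LL$ be given by \eqref{op}. Besides $x,y,s$ and $t$, introduce the variables
$$\xi\in\R^m,\qquad p,\eta\in\R^\ell,\qquad\theta\in\R^q,\qquad\sigma_{kj}\quad(1\le k\le\ell,\ 0\le j\le m).$$
All these variables together form $w\in\R^d$, with $d=5+2m+3\ell+m\ell+q$. Put
$$R_{k0}=\eta_k-\sum_\mu\theta_\mu A_{\mu k0}(t),\qquad R_{kj}=p_k\xi_j-\sum_\mu\theta_\mu A_{\mu kj}(t)\quad(j\ge1),$$
$$Y_0=\sum_{k,j}R_{kj}\,\p_{\sigma_{kj}},\qquad Y_1=\sum_{j=1}^m\xi_j\,\p_{t_j}+\sum_{k=1}^\ell\eta_k\,\p_{p_k},\qquad Y=Y_0+x_1Y_1 .$$

\begin{dfn}
The vector field \emph{associated with $\LL$} and the polynomial \emph{associated with $g$} are
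$$D_\LL=D_0+rY,\qquad \rho_g=x_1^7x_2^7\sum_\mu\theta_\mu g_\mu(t).$$
\end{dfn}

The field $D_\LL$ is triangular for the ordering $x,\xi,\eta,\theta,y,s,t,p,\sigma$.

\begin{thm}\label{PDE}
The equation $D_\LL h=\rho_g$ is solvable in the class $\mathcal C$ if and only if $\LL\varphi=g$ is. If $h$ solves the first equation, then the restrictions $\varphi_k$ of $\p h/\p p_k$ to the $t$-space solve the second.
\end{thm}

Since $\rho_{g'}-\rho_g=\rho_{g'-g}$, Theorems \ref{CR} and \ref{PDE} together give the following precise form of Theorem \ref{T3}.

\begin{thm}\label{main}
Let $M_g=M(D_\LL,\rho_g)\subset\C^N$, where $N=8+2m+3\ell+m\ell+q$. The germs $(M_g,0)$ and $(M_{g'},0)$ are equivalent in the class $\mathcal C$ if and only if $\LL\varphi=g'-g$ is solvable in that class. If $H$ is a formal equivalence between them, then the restrictions of $\p(u\circ H)/\p p_k$ to the $t$-space form a formal solution.
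\end{thm}

The coordinate $x_1$ is real on $M_g$, so these manifolds are nowhere minimal. Their codimension is at least $14$, and our results say nothing about hypersurfaces. We do not know the least ambient dimension in which Theorem \ref{T1} holds.

Theorem \ref{CR} is proved in Section 4, by comparing the Segre families. Theorem \ref{beta} is proved in Section 5, by matching two local solutions with different poles. Section 6 deduces Theorem \ref{PDE} from it. In Section 7 we choose particular operators and obtain the remaining statements of the Introduction.

\section{CR-manifolds associated with a vector field}

\subsection{The Segre family}
Let $M=M(D,\rho)$. For fixed $z$, formulas \eqref{param} define a polynomial automorphism $(u_0,v_0,\omega)\mapsto W$ of $\C^{d+2}$. Its inverse is polynomial in $(z,\bar z,W)$, and $M$ is the set where this inverse is real. Hence $M$ is a real-algebraic submanifold through $0$, and its slices $\{z=\mathrm{const}\}$ are maximally totally real in $\C^{d+2}$.

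It follows that $M$ is generic of CR-dimension one, and that its complex tangent lines project isomorphically onto the $z$-axis. Since $\operatorname{Im}v=|z|^2$ on $M$, the Levi form vanishes nowhere.

Conjugating \eqref{param} gives $\omega=\gamma_{iT}(\bar w)$. The complex defining equations of $M$ are therefore
\begin{gather*}
u=\bar u+2i\psi\bigl(z,\bar z,\gamma_{iT}(\bar w)\bigr)+J_\rho(2iT,\bar w),\\
v=\bar v+2iz\bar z,\qquad w=\gamma_{2iT}(\bar w).
\end{gather*}
We identify a vector field in the $W$-space with the column of its coefficients. Both $T$ and $\psi$ are divisible by $z^2\bar z^2$, so
\begin{equation}\label{Theta}
\Theta(z,\chi,\tau)=\tau+2iz\chi V_1+2i\chi^2\sum_{k=2}^{d+5}z^kV_k(\tau)+O(z^2\chi^3),
\end{equation}
where the remainder is a polynomial divisible by $z^2\chi^3$, and
\begin{equation}\label{V}
V_1=\p_v,\quad V_2=V_3=V_4=\p_u,\quad V_5=D+\rho\,\p_u,\quad V_{5+j}=w_j\,\p_u .
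\end{equation}
In particular, $M\cap\{z=0\}=\{0\}\times\R^{d+2}$.

\subsection{Rigidity of equivalences}
Let $M'=M(D,\rho')$, and denote its fields \eqref{V} by $V_k'$.

\begin{propos}\label{rigid}
Let $Z_0\in M\cap\{z=0\}$ and $Z_0'\in M'$ be sufficiently close to the origin, and let $H=(F,G)$ be a formal equivalence $(M,Z_0)\to(M',Z_0')$. Then $F=z$, and $G$ is independent of $z$ and has real coefficients. The $u$-component of $G$ is $u+h(w)$, where $Dh=\rho'-\rho$.
\end{propos}

\begin{proof}
We first show that $H$ preserves $\{z=0\}$. On $\mathcal M$ consider the multivector
$$\Omega=L_1\wedge L_2\wedge[L_1,L_2]\wedge[L_1,[L_1,L_2]].$$
Multiplying $L_1$ and $L_2$ by units multiplies $\Omega$ by a unit. Thus the ideal generated by the coefficients of $\Omega$ is preserved by formal equivalences.

By \eqref{L12} and \eqref{Theta},
$$B=-2izV_1-z^2\chi\,\tilde B(z,\chi,\tau),\qquad \tilde B(0,0,\tau)=4iV_2,$$
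with $\tilde B$ holomorphic near $0$. The two brackets in $\Omega$ are $B_z\cdot\p_\tau$ and $B_{zz}\cdot\p_\tau$. At the origin $B_z=-2iV_1$. The vector $B_{zz}$ is divisible by $\chi$, and the quotient equals $-8iV_2$ at the origin. So $\Omega$ is $\chi$ times a multivector that does not vanish near $0$, and the ideal in question is $(\chi)$.

The same holds for $M'$. Hence $\bar F(\chi,\tau)$ is $\chi$ times a unit. In other words, $F(0,W)=0$, and $\nu(W)=F_z(0,W)$ is a unit.

We now expand \eqref{basic} in powers of $\chi$. At $\chi=0$ it reads $G(z,\tau)=\bar G(0,\tau)$. Thus $G=G(W)$ and $\bar G=G$. The coefficient of $\chi$ gives
\begin{equation}\label{first}
z\,dG(V_1)=F(z,\tau)\,\bar\nu(\tau)\,V_1 ,
\end{equation}
so $F=z\nu(W)$. Consequently
$$\bar F=\chi\bar\nu(\tau),\qquad F(z,\Theta)=z\nu(\tau)+2iz^2\chi\,\nu_v(\tau)+O(\chi^2).$$
In the coefficient of $\chi^2$ in \eqref{basic}, the second derivatives of $G$ and the derivative $\nu_v$ occur only with the monomial $z^2$. The coefficients of $z^k\chi^2$ with $k\ge3$ therefore give
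\begin{equation}\label{tensor}
dG(V_k)=\nu^k\bar\nu^2\;V_k'\circ G,\qquad 3\le k\le d+5 .
\end{equation}

Comparing $k=3$ with $k=4$, we get $\nu=1$ and $dG(\p_u)=\p_u$. Then $k=5+j$ yields $w_j\circ G=w_j$, and \eqref{first} yields $dG(\p_v)=\p_v$. Hence $u\circ G=u+h(w)$. Finally, the $u$-component of \eqref{tensor} for $k=5$ is $Dh+\rho=\rho'$.
\end{proof}

\subsection{Proof of Theorem \ref{CR}}
The geometric assertions were checked in Section 4.1. Proposition \ref{rigid} gives the last assertion. It also gives the solvability of \eqref{coh} when a formal or holomorphic equivalence exists.

Let $H$ be a smooth equivalence. For real $w$ near $0$ the point $(0,0,0,w)$ lies in $M$, and we put $h(w)=u\circ H(0,0,0,w)$. Apply Proposition \ref{rigid} to the Taylor series of $H$ at each of these points. It shows that the smooth function $h$ is real and satisfies \eqref{coh} at each of them.

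Conversely, let $h$ be a solution of \eqref{coh} of class $\mathcal C$. We may assume $h(0)=0$. Put $\delta=\rho'-\rho$. In the parametrizations \eqref{param}, define an invertible map $M\to M'$ by
$$(z,u_0,v_0,\omega)\longmapsto(z,\,u_0+h(\omega),\,v_0,\,\omega).$$
It preserves $z,v,w$, and adds to $u$ the function
$$\hat h=h(\omega)+J_\delta(iT,\omega).$$
If $h$ is a power series, then $Dh=\delta$ gives $h(\gamma_\zeta(\omega))=h(\omega)+J_\delta(\zeta,\omega)$. So $\hat h=h(w)$, and our map is the restriction of $(z,u+h(w),v,w)$. This is an equivalence of class $\mathcal C$.

If $h$ is smooth, we must check that $\hat h$ is a CR-function. Let $\bar L$ be the $(0,1)$ vector field on $M$ with $\bar L\bar z=1$. It annihilates $z$ and $w=\gamma_{iT}(\omega)$. Since the flow preserves $D$, this gives $\bar L\omega=-iT_{\bar z}D(\omega)$. By \eqref{J},
$$\bar L\hat h=iT_{\bar z}\,(\p_\zeta-D)(h+J_\delta)\big|_{\zeta=iT}=iT_{\bar z}\,(\delta-Dh)=0 .$$
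The theorem is proved. \qed

\section{Polynomials with factorial decay}

\subsection{A factorization of the exponential}
Consider the ring
$$\mathcal R=\R[[c,P,Q]]/(c^2-P-Q),\qquad \deg c=1,\quad\deg P=\deg Q=2 .$$
Every element is uniquely a series in the monomials $c^\varepsilon P^jQ^k$ with $\varepsilon\in\{0,1\}$. We write $\Psi_n$ for the part of $\Psi$ of degree $n$. On homogeneous elements we use the norm
$$\Bigl\|\sum\alpha_{\varepsilon jk}\,c^\varepsilon P^jQ^k\Bigr\|=\sum|\alpha_{\varepsilon jk}|\,2^{-j-k}.$$
Multiplication by $c$ does not increase the norm, and does not decrease the exponents $j$ and $k$.

\begin{lem}\label{factor}
There is $E\in\mathcal R$ with $E_0=1$ and $\|E_n\|\le16^n/n!$ such that
\begin{enumerate}
\item[(i)] all monomials of $E$ have $k\le j$;
\item[(ii)] all monomials of $e^cE-1$ have $j<3k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi_1$ be the projection that keeps the monomials with $k>j$, and $\Pi_2$ the one that keeps those with $j\ge3k$. Define a linear operator by
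$$\mathcal K\Psi=e^{-c}\,\Pi_2\bigl(e^c\,\Pi_1\Psi\bigr).$$
This operator more than doubles degrees. Indeed, a monomial kept by $\Pi_1$ has degree $n\le4k-1$. After multiplication by $e^c$ and application of $\Pi_2$, only monomials with exponents $k'\ge k$ and $j'\ge3k'$ remain. Their degree is at least $8k>2n$.

Hence $\Phi=\sum_{l\ge0}\mathcal K^l(1-e^{-c})$ is well defined. It satisfies $\Phi_0=0$ and
\begin{equation}\label{fixed}
\Phi=1-e^{-c}+\mathcal K\Phi .
\end{equation}
Put $E=1-\Phi+\Pi_1\Phi$. Then $E_0=1$, and (i) holds. By \eqref{fixed},
$$e^cE=1+e^c\,\Pi_1\Phi-\Pi_2(e^c\,\Pi_1\Phi),$$
which gives (ii).

For the estimate, let $[\Psi]_n=\max_{l\le n}l!\,\|\Psi_l\|$. The projections do not increase $[\,\cdot\,]_n$, and the binomial formula gives $[e^{\pm c}\Psi]_n\le2^n[\Psi]_n$. The terms of $\mathcal K\Phi$ of degree at most $n$ depend only on the terms of $\Phi$ of degree at most $\lfloor n/2\rfloor$. So \eqref{fixed} implies
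$$[\Phi]_n\le1+4^n[\Phi]_{\lfloor n/2\rfloor}.$$
We claim that $[\Phi]_n\le16^n-1$. This holds for $n=0$. For $n\ge1$ it follows by induction, since $1+4^n(4^n-1)\le16^n-1$. As $\|E_n\|\le\|\Phi_n\|$ for $n\geq1$, the lemma is proved.
\end{proof}

\subsection{Proof of Theorem \ref{beta}}
The field $D_0$ annihilates $x_1$, $x_2$ and the polynomials
$$I_0=x_1^8y_1+x_2^8y_2,\qquad I_1=I_0y_1+x_2^8s,\qquad I_2=I_0y_2-x_1^8s .$$
They satisfy $I_0^2=x_1^8I_1+x_2^8I_2$. Therefore the substitution
$$c=\frac{I_0}{x_1^2x_2},\qquad P=\frac{x_1^4I_1}{x_2^2},\qquad Q=\frac{x_2^6I_2}{x_1^4}$$
respects the relation $c^2=P+Q$. It turns an element of $\mathcal R$ of degree $n$ into a first integral of $D_0$ that lies in $\R[x_1^{\pm1},x_2^{\pm1},y,s]$ and is homogeneous of degree $5n$ in $x$. Explicitly,
\begin{equation}\label{mono}
x_1^2\,c^\varepsilon P^jQ^k=I_0^\varepsilon I_1^jI_2^k\;x_1^{2-2\varepsilon+4(j-k)}\;x_2^{2(3k-j)-\varepsilon}.
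\end{equation}

The functions
$$a=\frac{x_1^6y_1}{x_2},\qquad b=-\frac{x_2^7y_2}{x_1^2}$$
have degree $5$ in $x$, and satisfy $D_0a=D_0b=r$ and $a=b+c$. With $E$ from Lemma \ref{factor}, define
\begin{equation}\label{two}
\beta_n=x_1^2\sum_{l=0}^n\frac{a^{n-l}}{(n-l)!}\,E_l=x_1^2\sum_{l=0}^n\frac{b^{n-l}}{(n-l)!}\,(e^cE)_l .
\end{equation}
The two sums agree, being the same homogeneous part of $e^aE=e^b(e^cE)$.

By (i) and \eqref{mono}, the first expression contains no negative powers of $x_1$. By (ii) and \eqref{mono}, the second contains no negative powers of $x_2$. So $\beta_n$ is a polynomial. The first expression also shows that $\beta_0=x_1^2$, that $D_0\beta_{n+1}=r\beta_n$, and that $\beta_n$ is homogeneous of degree $5n+2$ in $x$.

On the unit torus of $\C^5$ we have $|a|=1$, $|c|\le2$ and $|P|,|Q|\le3$. A monomial of degree $l$ is thus bounded there by
$$2^\varepsilon3^{j+k}\le3^l\,2^{-j-k}.$$
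Hence $|E_l|\le3^l\|E_l\|\le48^l/l!$, and \eqref{two} gives $|\beta_n|\le49^n/n!$ on the torus. The maximum principle extends this bound to the polydisc. \qed

\section{Vector field associated with a linear system}

In this section $D=D_\LL=D_0+rY$.

\subsection{Absence of higher obstructions}

\begin{propos}\label{solve}
Let $f$ be a function of class $\mathcal C$ that does not depend on $y$ and $s$. Then the equation $Dh=x_1^2rf$ has a solution of class $\mathcal C$.
\end{propos}

\begin{proof}
Consider the series
\begin{equation}\label{series}
h=\sum_{n\ge0}(-1)^n\beta_{n+1}\,Y^nf .
\end{equation}
Since $D_0(Y^nf)=0$ and $Y\beta_{n+1}=0$, we have
$$D(\beta_{n+1}Y^nf)=r\beta_nY^nf+r\beta_{n+1}Y^{n+1}f .$$
The $n$-th term of \eqref{series} vanishes to order at least $5n+7$ along $\{x=0\}$. So \eqref{series} is a well-defined formal series in $x$, and $Dh$ telescopes to $r\beta_0f=x_1^2rf$. This settles the formal class.

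Let $f$ be convergent. The functions $Y^nf/n!$ are the Taylor coefficients, with respect to time, of $f$ composed with the flow of $Y$. By Cauchy's inequalities, $|Y^nf|\le C^{n+1}n!$ on a fixed complex neighbourhood of $0$. If also $|x_1|,|x_2|\le\epsilon$ and $|y_1|,|y_2|,|s|\le1$, then Theorem \ref{beta} bounds the $n$-th term of \eqref{series} by $\epsilon^{5n+7}(49C)^{n+1}$. The series therefore converges for small $\epsilon$.

Let $f$ be smooth. Borel's theorem gives a smooth function $h_1$ whose Taylor expansion along $\{x=0\}$ is \eqref{series}. Multiply $x_1^2rf-Dh_1$ by a cut-off function equal to $1$ near $0$. We obtain $f_1\in C_0^\infty(\R^d)$, flat along $\{x=0\}$, and it remains to solve $Dh_2=f_1$.

For real $x\ne0$, the function
$$S=\frac{x_2^8y_1-x_1^8y_2}{x_1^{16}+x_2^{16}}$$
satisfies $DS=1$. Put
$$h_2(w)=\int_{-S(w)}^0f_1(\gamma_\zeta(w))\,d\zeta=S(w)\int_0^1f_1\bigl(\gamma_{-\kappa S(w)}(w)\bigr)\,d\kappa .$$
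Then $Dh_2=f_1$ for $x\neq0$.

For bounded $w$, each derivative of $S$ and of $w\mapsto\gamma_{-\kappa S(w)}(w)$ grows at most like a power of $1/|x|$, because the flow is polynomial. The flow preserves $x$, and each derivative of $f_1$ is $O(|x|^K)$ for every $K$, uniformly on $\R^d$. Hence each derivative of $h_2$ is locally $O(|x|^K)$ for every $K$. So $h_2$ extends smoothly by zero to $\{x=0\}$, and $h=h_1+h_2$ is the required solution.
\end{proof}

\subsection{Proof of Theorem \ref{PDE}}
Suppose that $\LL\varphi=g$ with $\varphi$ of class $\mathcal C$. Set
$$h_0=\sum_kp_k\varphi_k(t)-x_1\sum_{k,j}\sigma_{kj}\,\p_j\varphi_k(t),\qquad f=Y_1\Bigl(\sum_{k,j}\sigma_{kj}\,\p_j\varphi_k(t)\Bigr).$$
By the definition of $R_{kj}$,
$$Y_1\Bigl(\sum_kp_k\varphi_k\Bigr)-\sum_{k,j}R_{kj}\,\p_j\varphi_k=\sum_\mu\theta_\mu(\LL\varphi)_\mu .$$
Thus $Yh_0=x_1\sum_\mu\theta_\mu g_\mu-x_1^2f$. As $D_0h_0=0$, we get $Dh_0=\rho_g-x_1^2rf$. Adding the solution given by Proposition \ref{solve}, we solve $Dh=\rho_g$ in the class $\mathcal C$.

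Conversely, let $Dh=\rho_g$ with $h$ of class $\mathcal C$. Put $h^{(0)}=h|_{x=0}$ and $h^{(1)}=\p_{x_1}h|_{x=0}$. In the Taylor expansion of $D_0h$ in $x$, every monomial is divisible by $x_1^8$ or by $x_2^8$. The coefficient of $x_1^7x_2^7$ in $Dh=\rho_g$ therefore gives
\begin{equation}\label{obstr}
Y_1h^{(0)}+\sum_{k,j}R_{kj}\,\p_{\sigma_{kj}}h^{(1)}=\sum_\mu\theta_\mu g_\mu(t).
\end{equation}
Let $\varphi_k(t)$ and $b_{kj}(t)$ be the restrictions of $\p_{p_k}h^{(0)}$ and $\p_{\sigma_{kj}}h^{(1)}$ to the $t$-space. Apply to \eqref{obstr} the operators $\p_{\eta_k}$, $\p_{p_k}\p_{\xi_j}$ and $\p_{\theta_\mu}$ in turn, each time restricting to the $t$-space. We obtain
$$\varphi_k+b_{k0}=0,\qquad \p_j\varphi_k+b_{kj}=0\quad(j\ge1),\qquad-\sum_{k,j}A_{\mu kj}\,b_{kj}=g_\mu .$$
Eliminating the $b_{kj}$ gives $\LL\varphi=g$, and $\varphi$ is of class $\mathcal C$. \qed

\smallskip

This also completes the proof of Theorems \ref{main} and \ref{T3}.

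\section{Comparison of the three classifications}

\begin{proof}[Proof of Theorem \ref{T1}]
Take Euler's operator $\LL\varphi=t^2\varphi'+\varphi$, and let $M_\lambda$ be the manifold $M_g$ with $g=\lambda t$. Here $m=\ell=q=1$, so $N=15$. Explicitly, $M_\lambda=M(D,\lambda x_1^7x_2^7\theta t)$, where
$$D=D_0+x_1^6x_2^7\bigl((\eta-\theta)\p_{\sigma_0}+(p\xi-\theta t^2)\p_{\sigma_1}\bigr)+x_1^7x_2^7(\xi\p_t+\eta\p_p).$$
By Theorem \ref{main} and linearity, it is enough to show that $t^2\varphi'+\varphi=t$ has a smooth solution but no convergent one.

The only formal solution is $\sum_{n\ge0}(-1)^nn!\,t^{n+1}$, which diverges. On the other hand, let
$$\varphi_*(t)=\operatorname{Re}\int_0^{e^{i\pi/4}\infty}\frac{t\,e^{-\zeta}}{1+t\zeta}\,d\zeta,\qquad t\in\R .$$
On the ray of integration $|1+t\zeta|\ge1/\sqrt2$. We may thus differentiate under the integral sign any number of times, and $\varphi_*$ is smooth. Moreover,
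$$(t^2\p_t+1)\,\frac{t\,e^{-\zeta}}{1+t\zeta}=-\p_\zeta\,\frac{t\,e^{-\zeta}}{1+t\zeta},$$
so $t^2\varphi_*'+\varphi_*=t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Take a formal equivalence $(M_0,0)\to(M_1,0)$ from Theorem \ref{T1}. A holomorphic map $(M_0,0)\to(M_1,0)$ with the same $1$-jet would be invertible, hence a holomorphic equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We apply Theorem \ref{main} with $m=2$ and $\ell=q=1$, so that $N=18$.

(a) Let $\LL=t_1^2\p_1+1$ and $g=t_1f(t_2)$, where $f$ is a real polynomial. The equation $\LL\varphi=g$ has the smooth solution $\varphi_*(t_1)f(t_2)$. Its only formal solution is $f(t_2)\sum(-1)^nn!\,t_1^{n+1}$, which diverges unless $f=0$.

(b) Let $\LL=(1-t_1)(1-t_1t_2\p_1)$ and $g=\lambda\in\R$. The equation $\LL\varphi=\lambda$ has the formal solution
$$\lambda\sum_{n\ge0}\frac{t_1^n}{1-nt_2}.$$
If $\varphi$ is a smooth solution, then $(1-nt_2)\,\p_1^n\varphi(0,t_2)=\lambda\,n!$ for all $n$ and all $t_2$ in a fixed neighbourhood of $0$. Taking $t_2=1/n$ with $n$ large gives $\lambda=0$.

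(c) For an irrational $\alpha>0$, let
$$\LL=(1-t_1)(1-t_2)\bigl(t_1\p_1+1-\alpha(t_2\p_2+1)\bigr).$$
The equation $\LL\varphi=1$ has the unique formal solution
$$\varphi=\sum_{j,k\ge1}\frac{t_1^{j-1}t_2^{k-1}}{j-\alpha k}.$$
So the manifolds with $g=0$ and $g=1$ are formally equivalent. By the last assertion of Theorem \ref{main}, every formal equivalence has $1/(j-\alpha k)$ among its Taylor coefficients of order $j+k-1$.

For each $n$, consider the set of $\alpha>0$ such that $|j-\alpha k|<1/K_{j+k-1}$ for some $j,k\geq 1$ with $j+k\ge n$. It is open and contains all positive rationals. By Baire's theorem some irrational $\alpha$ lies in all these sets, and this $\alpha$ gives the required pair.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Write the field as $X(t)=\Lambda t+f(t)$, with $f=O(|t|^2)$. Composing with a linear map, we may assume that a linearizing transformation has the form $t+\phi(t)$, with $\phi=O(|t|^2)$. In each of the three classes such a $\phi$ can be written as $\sum_{j,k}t_jt_k\varphi_{jk}$, with vector functions $\varphi_{jk}$ of the same class. The linearization condition is
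$$d\phi(X)-\Lambda\phi=-f .$$
This is a linear system with polynomial coefficients for the $\varphi_{jk}$, and Theorem \ref{T3} applies.
\end{proof}

\end{document}
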